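\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bW}{\mathbf W}
\newcommand{\sym}[2]{\Big(\frac{#1}{#2}\Big)}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{A Reciprocity Law for the Fourier Coefficients of the Quartic Theta Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tau(m)$ be the Fourier coefficients of the theta function on the four-fold cover of $SL_2$ over a number field containing $i$. For squarefree $m$ the Hecke operators do not determine them, and Patterson's conjecture predicts only their squares. We prove a law for the coefficients themselves, signs included, at indices which are fourth powers at the bad places. If $a,b,c$ are coprime and the conic $ax^2+by^2=cz^2$ has a point, then $\tau(abc)$ is $\tau(a)\tau(b)\tau(c)$ times an explicit product of symbols in the coordinates of the point. This determines the coefficient at a product of such primes from the coefficients at the primes, and shows that the theta function detects R\'edei's triple symbol. The law comes from a non-generic theta representation of $Sp_4$.
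\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Whittaker functionals on representations of an $r$-fold metaplectic cover are in general not unique. This raises a local and a global question. The local question is when they all vanish. Ginzburg \cite{G} studied it for unramified representations, and conjectured that, apart from a few cases, non-generic theta representations account for all such vanishing. The global question is to find the Whittaker coefficients of the theta functions which are generic. It goes back to Kubota \cite{Ku}, and even for $SL_2$ it has been answered only for $r=2$ and, by Patterson \cite{P1}, for $r=3$. Here we use a non-generic theta representation to attack the case $r=4$.

Let $F$ be a number field containing $i$, and let $\psi$ be a nontrivial character of $F\backslash\A$. Let $\mu_v(t)=\pm1$ be the Weil index of $x\mapsto\psi_v(tx^2)$. We choose $\psi$ so that $\mu_v(1)=1$ for all $v$. Let $S$ be a finite set of places containing the archimedean and dyadic ones, such that $\psi$ is unramified outside $S$ and $\cO_S$ is principal. Put $\mu_S=\prod_{v\in S}\mu_v$ and $N(c)=|c|_S$. The coefficients of the theta function are the residues at $s=1/4$ of
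\begin{equation}\label{kubota}
D_S(s,m,\Psi)=\sum_{c}\frac{g(m,c)\Psi(c^S)}{N(c)^{1+s}},\qquad
g(m,c)=\sum_{d\bmod c}\sym dc_4\psi_S(md/c).
\end{equation}
Here $c$ runs over the nonzero elements of $\cO_S$ modulo units, and $\Psi$ lies in a finite-dimensional space $\cT^S$ of weights, defined in Section \ref{basic}.

Let $\cM$ be the set of squarefree elements of $\cO_S$ which lie in $F_S^{\times4}$. We will see that for $m\in\cM$ there is a unique number $\tau(m)$ such that
\[
N(m)^{1/8}\Res_{s=1/4}D_S(s,m,\Psi)=\tau(m)\Res_{s=1/4}D_S(s,1,\Psi)\qquad(\Psi\in\cT^S).
\]
For $F=\mathbb Q(i)$ one may take the standard $\psi$ and $S=\{\infty,1+i\}$. Then $\cM$ contains every squarefree $m\equiv1\bmod(1+i)^7$.

The Hecke relations \cite{K-P,S1} reduce all coefficients to those of squarefree index. For these, Patterson \cite{P2,E-P} conjectured a formula which in our notation reads
\begin{equation}\label{patt}
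\tau(m)^2=\overline{G(m)}\prod_{p\mid m}(1+\mu_p(m)),\qquad G(m)=N(m)^{-1/2}g(1,m).
\end{equation}
Hoffstein \cite{Ho} proved the analogue over a rational function field, and Suzuki \cite{S2} obtained results on the arguments of the coefficients. See \cite{D-D-H-L,dF-D-H} for recent accounts. Formula \eqref{patt} leaves open one sign for every $m$ with $\tau(m)\ne0$. Our subject is these signs.

\begin{problem}
How is $\tau(m)$ itself related to the coefficients at the divisors of $m$?
\end{problem}

We know of no earlier answer, proved or conjectured. Ours is the following law.

\begin{theorem}\label{th1}
Let $a,b,c\in\cM$ be pairwise coprime. Let $x,y,z$ be nonzero elements of $\cO_S$ with
\[
ax^2+by^2=cz^2,\qquad \gcd(x,y)=\gcd(c,z)=1 .
\]
Then, for any square root of $c/a$ in $F_S$,
\[
\tau(abc)=\sym ba_4\sym{ab}z_4\sym yx_2\,\mu_S(x)\,
\mu_S\Big(1+\frac zx\sqrt{c/a}\Big)\;\tau(a)\tau(b)\tau(c).
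\]
\end{theorem}

The second Weil index equals $1$ when $y/x$ is small at the finite places of $S$. The law is strong enough to reduce composite indices to primes.

\begin{corollary}\label{cor1}
Let $m=\pi_1\cdots\pi_k$, where the $\pi_j\in\cM$ are non-associated primes. Then $\tau(m)=0$ unless $m/\pi_j$ is a square modulo $\pi_j$ for every $j$. In that case $\tau(m)=\zeta\,\tau(\pi_1)\cdots\tau(\pi_k)$, where $\zeta$ is a fourth root of unity given by fewer than $k$ applications of Theorem \ref{th1}.
\end{corollary}

For Gauss sums the analogous root of unity is a product of residue symbols of pairs of primes. For $\tau$ a nonabelian symbol intervenes.

\begin{corollary}\label{cor2}
Let $a,b,c\in\cM$ be non-associated primes, each a square modulo the other two. Then
\[
\tau(abc)\,\tau(a)\tau(b)\tau(c)=\mathrm R(a,b,c)\,\tau(ab)\tau(bc)\tau(ca),
\]
where $\mathrm R(a,b,c)=\big(\frac{x+y\sqrt{-a}}{c}\big)_2$ is R\'edei's symbol \cite{R}. Here $x^2+ay^2=bz^2$, with $\gcd(x,y)=\gcd(bc,z)=1$ and with $y/x\neq0$ small at the finite places of $S$.
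\end{corollary}

The symbol $\mathrm R(a,b,c)$ is the Frobenius of $c$ in a dihedral extension of degree $8$. So it is not given by congruence conditions on $c$.

These statements parallel knot theory. The Jones polynomial of a link at $i$ vanishes unless each component has even linking number with the rest. Otherwise it is a power of $\sqrt2$ with a sign given by the Arf invariant \cite{Mu}. R\'edei's symbol corresponds to the triple linking number \cite{Mo}. This analogy is not used in the proofs.

The proof has two parts. In Section \ref{sl2} we multiply a form on the cover of $SL_2$ by a quadratic theta function, as in \cite{B-H}. Since $\frac14+\frac14+\frac12=1$, Zagier's regularized Rankin--Selberg integral \cite{Z} has a double pole. Its leading term expresses each Whittaker coefficient of the form through the constant term. Double poles of such convolutions were part of the evidence for \eqref{patt}; see \cite{Br-H,C-F-H}.

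In Section \ref{sp4} we apply this to the Fourier--Jacobi coefficients of the non-generic theta representation of the four-fold cover of $Sp_4$, studied by Leslie \cite{Le}. The idea of reaching rank one theta functions by descent from non-generic ones is due to Friedberg and Ginzburg \cite{F-G}, who used other covers. We obtain a formula for the Siegel Fourier coefficients. Their invariance under $SL_2(\cO_S)$ gives Theorem \ref{th1}. Formula \eqref{patt} for $m\in\cM$ is needed, and is proved along the way.

We do not determine the sign of $\tau(\pi)$ at a prime $\pi$. Nor do we compare indices in different cosets of $F_S^{\times4}$.

\section{Basic Definitions and Notations}\label{basic}
The letter $p$ denotes a place outside $S$, with uniformizer $\varpi$ and residue cardinality $q$. Additive measures are self-dual. We regard $F_S^\times$ as a subgroup of $\A^\times$, and write $c=c_Sc^S$ for $c\in F^\times$. Let $(s,t)=\prod_v(s_v,t_v)_v$ be the quartic Hilbert symbol, normalized by $(\varpi,u)_p=(u/p)_4$. Put $[s,t]=(s,t)^2$.

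By \cite{W}, $\mu_v(st)=[s,t]_v\mu_v(s)\mu_v(t)$, and $\mu=\prod_v\mu_v$ is trivial on $F^\times$. Also $\mu_p$ is trivial on units, and $\mu_p(\varpi)=q^{-1/2}\sum_u(u/p)_2\psi_p(u/\varpi)$. Our condition on $\psi$ can always be met. Rescale any character by a prime element lying in suitable square classes at the bad places, and use the product formula at that prime.

In the four-fold cover of $SL_2$, let $n(b)$ and $\bar n(b)$ be the canonical lifts of the upper and lower unipotent matrices. Put $w=n(-1)\bar n(1)n(-1)$ and $h(t)=n(t)\bar n(-1/t)n(t)w$. Then
\begin{equation}\label{rel}
\begin{gathered}
h(s)h(t)=(s,t)h(st),\qquad wh(t)w^{-1}=h(1/t),\qquad wn(b)w^{-1}=\bar n(-b),\\
wn(b)=n(-1/b)h(1/b)\bar n(1/b).
\end{gathered}
\end{equation}
The splittings over $SL_2(F)$ and over $K_p=SL_2(\cO_p)$ agree with the canonical lifts. We write $K$ for the inverse image of the standard maximal compact subgroup.

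Consider functions $\Psi$ on $\A^\times$ such that $\Psi(\xi t)=(t,\xi)\Psi(t)$ for $\xi\in F^\times$, and $\Psi(a^2t)=[a,t]\Psi(t)$ for $a\in\A^\times$. Put $r(a)\Psi(t)=(t,a)\Psi(ta)$. Then
\[
r(a)r(b)=(a,b)r(ab),\quad r(a^2)=1,\quad r(1/a)=r(a),\quad r(\xi)\Psi(t)=[t,\xi]\Psi(t).
\]
Let $\cT^S$ be the space of those $\Psi$ fixed by $r(\prod_{p\notin S}\cO_p^\times)$, and put $\cT=\bigcup_S\cT^S$. The space $\cT^S$ consists of the sections of a line bundle on the finite set $F_S^\times/\cO_S^\times F_S^{\times2}$. It is irreducible under $r(F_S^\times)$, because $r(\cO_S^\times)$ separates the points of this set and $r(F_S^\times)$ permutes them transitively. Put $\langle\Psi,\Psi'\rangle=\int_C\Psi\overline{\Psi'}$, where $C=\A^\times/F^\times\A^{\times2}$ has volume one.

Let $I(s)$ be the space of smooth genuine $\cT$-valued functions with
\[
f(n(b)h(t)g)=|t|^{1+s}r(t)f(g).
\]
We identify $f$ with the scalar function $f(g)(1)$. Unless we say otherwise, $f$ is $K$-finite and is fixed by $K_p$ for $p\notin S$.

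Let $E(f,s)$ be the Eisenstein series; we use \cite{M-W} for its theory. Its constant term is $f+M(s)f$. Here $M(s)=\zeta^S(4s)\zeta^S(4s+1)^{-1}M_S(s)$, and $M_Sf(g)=\int_{F_S}f(wn(b)g)\,db$ converges for $\Re s>0$. So the only pole in $\Re s>0$ is a simple one at $s=1/4$. Put
\[
\theta_f=\Res_{s=1/4}E(f,s),\qquad \kappa=\Res_{s=1}\zeta^S(s),\qquad c_S=\kappa/(4\zeta^S(2)).
\]
The function $\theta_f$ is determined by its constant term $M^*f=c_SM_Sf$. By the Langlands quotient theorem \cite{B-J}, the functions $\theta_f$ form an irreducible module for the cover of $SL_2(F_S)$.

Write $W_m(\varphi)(g)=\int_{F\backslash\A}\varphi(n(b)g)\psi(-mb)\,db$ and $\varphi_0=W_0(\varphi)$. For $m\in F_S^\times$ put
\[
J_mf(g)=\int_{F_S}f(wn(b)g)\psi(-mb)\,db,\qquad J_mf=J_mf(1).
\]
For $\Re s\le0$ this means the Fourier transform of a tempered distribution. It is smooth in $m\in F_S^\times$ and continuous in $f$, and at a finite place it is the limit of the integrals over large balls. By \eqref{rel},
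\begin{equation}\label{Jscale}
J_mf(h(t)g)=|t|^{1-s}r(t)J_{mt^2}f(g)\qquad(t\in F_S^\times).
\end{equation}
Every element of $\cT^S$ is of the form $J_mf$ with $f\in I(1/4)$. To see this, take $f$ spherical at infinity and supported in the big cell at the finite places of $S$.

Finally, $\omega_m$ is the Weil representation. It is given locally by
\begin{align*}
\omega_m(n(b))\Phi(u)&=\psi(-mbu^2)\Phi(u),\\
\omega_m(h(t))\Phi(u)&=\mu_v(m)\mu_v(mt)|t|^{1/2}\Phi(tu),\\
\omega_m(w)\Phi(u)&=\mu_v(m)|2m|^{1/2}\textstyle\int\Phi(t)\psi(\pm2mtu)\,dt .
\end{align*}
The sign in the last line will not matter.

\section{The Group $SL_2$}\label{sl2}
We first derive the Hecke relations of \cite{K-P} in the form we need. At $p\notin S$ the space $\cT$ is a multiple of an irreducible representation $V$ of the torus, with basis $e$, $r(\varpi)e$. A unit $u$ fixes $e$ and acts on $r(\varpi)e$ by $(u/p)_2$. Let $I_p(s)$ be induced from $V$, and let $f^\circ$ be its spherical vector with $f^\circ(1)=e$. For $m\in\cO_p$, \eqref{rel} gives the local integral
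\begin{equation}\label{sph}
J_mf^\circ=e+\sum_{k\ge1}q^{-k(1+s)}\sum_{u\in(\cO_p/p^k)^\times}\sym up_4^k\psi(-mu/\varpi^k)\,r(\varpi^k)e .
\end{equation}
Multiplying over $p$, we get $W_m(E(f,s))(g)=D_S(s,m,J_mf(g))$ for nonzero $m\in\cO_S$ and $g$ over $F_S$. We put
\[
\lambda_m(\Psi)=c_S^{-1}\Res_{s=1/4}D_S(s,m,\Psi),\qquad
g_p(m)=\sum_{u\bmod p}\sym up_4\psi_p(-mu/\varpi).
\]

Let $\Theta_p\subset I_p(-1/4)$ be the image of the local intertwining operator $M_p$. It is irreducible. Let $f^\flat\in I_p(1/4)$ be supported in the big cell, with $f^\flat(wn(b))=1_{\cO_p}(b)e$.

\begin{lemma}\label{lem1}
At $s=1/4$ we have $M_pf^\circ=(1+q^{-1})M_pf^\flat$. Let $m$ be a unit, and let $W$ be a Whittaker function of the spherical vector of $\Theta_p$ for the character $\psi(mb)$. Then for $k\ge0$
\[
W(h(\varpi^{2k}))=q^{-3k/2}W(1),\qquad
W(h(\varpi^{2k+1}))=q^{-3(k+1)/2}\,\overline{g_p(m)}\,W(1).
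\]
\end{lemma}
\begin{proof}
By \eqref{rel},
\begin{equation}\label{conv}
M_pf(wn(b))=\int|c|^{-3/4}r(c)f(wn(b-c))\,dc .
\end{equation}
The vector $M_pf^\flat$ is Iwahori-fixed. Its value at $1$ is $e$, and its value at $w$ is $(1-q^{-1})\sum_{k\geq0}q^{-k}e=e$. So it is spherical. Since $M_pf^\circ(1)=(1+q^{-1})e$, the first claim follows.

Every Whittaker functional on $I_p(1/4)$ is $\ell\circ J_m$ with $\ell\in V^*$; see \cite[I.3]{K-P}, \cite{Gao}. Suppose it factors through $M_p$. The first claim and \eqref{sph} give $\ell(e)+q^{-5/4}g_p(m)\ell(r(\varpi)e)=(1+q^{-1})\ell(e)$. That is,
\begin{equation}\label{hecke0}
\ell(r(\varpi)e)=q^{-3/4}\,\overline{g_p(m)}\,\ell(e).
\end{equation}
Now replace $f^\circ$ by $(1+q^{-1})f^\flat$, and use $J_mf^\flat(h(t))=1_{\cO_p}(t)|t|^{3/4}r(t)e$.
\end{proof}

\begin{proposition}\label{prop1}
The number $\lambda_m(\Psi)$ does not change when $S$ is enlarged. So $\lambda_m$ is a functional on $\cT$ for each $m\in F^\times$. We have $\lambda_{m\xi^2}=\lambda_m\circ r(\xi)$ for $\xi\in F^\times$. If $m$ is a unit at $p$ and $r(\cO_p^\times)$ fixes $\Psi$, then $\lambda_m(r(\varpi)\Psi)=q^{-3/4}\,\overline{g_p(m)}\,\lambda_m(\Psi)$.
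\end{proposition}
\begin{proof}
We have $W_m(\theta_f)(g)=c_S\lambda_m(J_mf(g))$. Replacing $f^\circ$ by $(1+q^{-1})f^\flat$ at $p$ does not change $\theta_f$, and $c_S=(1+q^{-1})c_{S\cup\{p\}}$. This gives the first claim. The second follows from $W_{m\xi^2}(\theta_f)(1)=W_m(\theta_f)(h(\xi))$ and \eqref{Jscale}. The third is \eqref{hecke0}.
\end{proof}

We say that a function is of \emph{theta type} at $p$ if it is fixed by $K_p$ and generates at $p$ either $0$ or a copy of $\Theta_p$.

\begin{proposition}\label{prop2}
Let $\varphi$ be a smooth, genuine, $K$-finite function of uniform moderate growth, left invariant under $SL_2(F)$. Assume that $\varphi_0\in I(-1/4)$, and that $\varphi$ is of theta type at every $p\notin S$. Then $\varphi$ is the sum of some $\theta_f$ and a cuspidal function. Moreover, for $m\in\cO_S^\times$ and $\Psi\in\cT^S$,
\begin{equation}\label{key}
W_m(\varphi)(1)\,\overline{\lambda_m(\Psi)}=2\,\langle J_m\varphi_0,\Psi\rangle .
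\end{equation}
\end{proposition}
\begin{proof}
Suppose first that $\varphi$ is an automorphic form. Let $\Phi=\Phi_S\otimes\bigotimes_p1_{\cO_p}$ be $K$-finite, and put
\[
\vartheta(g)=\sum_{\xi\in F}\omega_m(g)\Phi(\xi),\qquad H_0=\varphi_0\vartheta_0,\qquad H_1=(\varphi\vartheta)_0-H_0 .
\]
Then $\overline{H_0}\in I(1/4)$, and $H_1$ decreases rapidly in the cusp. Put $\Psi^*(t)=\mu(mt)\overline{\Psi(t)}$, which lies in $\cT^S$. For large $\Re s$ define
\[
R(s)=\int_{F^\times\backslash\A^\times}H_1(h(t))\Psi^*(t)|t|^{s-1}d^\times t .
\]
We take $d^\times t=dt/|t|$ on $F_S^\times$, and give $\cO_p^\times$ volume one. Then $F^\times\backslash\A^1$ has volume $\kappa$. We compute the leading term of $R$ at $s=1/4$ in two ways.

Write $\{f_1,f_2\}=\kappa\int_K\int_Cf_1(k)f_2(k)\,dk$. Let $f$ be a flat section of $I(s)$, and let $\Lambda E$ be $E(f,s)$ truncated at height $1$. For large $\Re s$, $\Lambda E$ is the sum over $B(F)\backslash SL_2(F)$ of $f\cdot1_{\mathrm{ht}\le1}-M(s)f\cdot1_{\mathrm{ht}>1}$, where $B$ is the Borel subgroup. Unfolding as in \cite{Z}, we get
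\[
\int H_1f=\int\varphi\vartheta\,\Lambda E+\int_{\mathrm{ht}>1}H_1\,(f+M(s)f)
-\frac{\{H_0,f\}}{s+1/4}+\frac{\{H_0,M(s)f\}}{s-1/4}.
\]
The integrals involving $H_1$ are over the elements $h(t)k$, with measure $|t|^{-2}d^\times t\,dk$. At $s=1/4$ the first three terms on the right have at most simple poles. In the last term the coefficient of $(s-1/4)^{-2}$ is $\{H_0,M^*f\}=\{M^*H_0,f\}$. Since $H_0$ and $H_1$ are $K$-finite, we can choose $f$ so that on their $K$-types integration against $f$ is evaluation at $1$ against $\Psi^*$. Hence $R$ is meromorphic, and
\begin{equation}\label{lead}
\lim_{s\to1/4}(s-\tfrac14)^2R(s)=\kappa c_S\int_{F_S}\langle\varphi_0(wn(b)),\Psi\rangle\int_{F_S}\Phi_S(t)\psi(-mbt^2)\,dt\,db .
\end{equation}
Here we used $\mu_S(m)=|2m|_S=1$.

On the other hand, $H_1(g)=\sum_{\xi\in F^\times}W_m(\varphi)(h(\xi)g)\,\omega_m(h(\xi)g)\Phi(1)$. So $R(s)$ unfolds to an integral over $\A^\times$. By Lemma \ref{lem1}, the terms $\varpi^{2k}$ and $\varpi^{2k+1}$ at $p$ have weights $q^{-k(2s+1/2)}$ and $q^{-k(2s+1/2)}\,\overline{g_p(m)}\,q^{-1-s}$. Comparing with \eqref{sph}, we get
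\begin{equation}\label{unf}
R(s)=\zeta^S(2s+\tfrac12)\int_{F_S^\times}W_m(\varphi)(h(t))\,\Phi_S(t)|t|^{s-1/2}\,\overline{D_S(\bar s,m,r(t)\Psi)}\,d^\times t .
\end{equation}

Let $\varphi=\theta_f$. By \eqref{Jscale}, $W_m(\varphi)(h(t))\ll|t|^{3/4}$ on $F_S^\times$, so the integral in \eqref{unf} converges near $s=1/4$. The limit in \eqref{lead} therefore equals
\[
\frac{\kappa c_S}2\int_{F_S}W_m(\varphi)(h(t))\,\Phi_S(t)|t|^{-5/4}\,\overline{\lambda_m(r(t)\Psi)}\,dt .
\]
Both expressions for the limit are continuous in the Schwartz function $\Phi_S$, so they agree for all $\Phi_S$. Letting $\Phi_S$ tend to the delta function at $1$ gives \eqref{key}.

Next let $\varphi$ lie in an irreducible cuspidal representation. We must show that $W_m$ vanishes on this representation if $\lambda_m(\Psi)\ne0$. Suppose it does not. The cover splits at infinity, so we may change $\varphi$ at $S$ to make $W_m(\varphi)$ the product of an archimedean factor $W_\infty$ and a finite factor, both nonzero at $1$. At the finite places of $S$ take $\Phi$ to be the characteristic function of a small neighborhood of $1$. Then \eqref{unf} is a nonzero constant times
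\[
\zeta^S(2s+\tfrac12)\,\overline{D_S(\bar s,m,\Psi)}\int_{F_\infty^\times}W_\infty(h(t))\Phi_\infty(t)|t|^{s-1/2}d^\times t .
\]
By the asymptotic expansion of $W_\infty$ \cite{Wa}, the last integral is a meromorphic family of tempered distributions in $\Phi_\infty$. It does not vanish at $s=1/4$, as one sees from functions supported near $1$. So it does not vanish there for some $K$-finite $\Phi_\infty$. Then $R$ has a pole of order at least two. This contradicts \eqref{lead}, since $\varphi_0=0$.

A general $\varphi$ is square-integrable, together with its derivatives. Write $\varphi=\varphi_c+\varphi_r$, with $\varphi_c$ cuspidal and $\varphi_r$ orthogonal to the cusp forms. A central differential operator which kills $I(-1/4)$ makes $\varphi$ cuspidal, and hence kills $\varphi_r$. So $\varphi_r$ lies in the residual spectrum. As its constant term is in $I(-1/4)$, it is some $\theta_f$. The projections of $\varphi_c$ to irreducible cuspidal representations are of theta type outside $S$. So $W_m(\varphi_c)=0$ if $\lambda_m(\Psi)\neq0$, and \eqref{key} follows.
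\end{proof}

\begin{proposition}\label{prop3}
The functional $\lambda_1$ is not zero on $\cT^S$. For $m\in\cM$ there is a number $\tau(m)$ with $N(m)^{1/8}\lambda_m=\tau(m)\lambda_1$ on $\cT^S$, and $|\tau(m)|^2=\prod_{p\mid m}(1+\mu_p(m))$.
\end{proposition}
\begin{proof}
Formula \eqref{conv} holds at every place. Hence $J_m(M_Sf)=\Gamma(m)J_mf$, where
\[
\Gamma(m)=\int_{F_S}|c|^{-3/4}\psi(-mc)r(c)\,dc .
\]
Apply \eqref{key} to $\theta_f$, after adding the primes dividing $m$ to $S$. At such a prime, the coefficient of $e$ in \eqref{sph} with $s=-1/4$ is $1+\mu_p(m)$. Thus for $\Psi',\Psi\in\cT^S$
\[
\lambda_m(\Psi')\overline{\lambda_m(\Psi)}=2\prod_{p\mid m}(1+\mu_p(m))\,\langle\Gamma(m)\Psi',\Psi\rangle .
\]
As $m\in F_S^{\times4}$, we have $\Gamma(m)=N(m)^{-1/4}\Gamma(1)$. It remains to show that $\Gamma(1)\ne0$.

Conjugation by $r(t)$ multiplies $r(c)$ by $[t,c]$, so $r(c)$ has trace zero unless $c$ is a square. Therefore the trace of $\Gamma(1)$ is a positive multiple of the product, over the finite $v\in S$, of $\int|t|^{-1/2}\psi_v(-t^2)\,dt$. Each factor is a positive combination of the integrals of $\psi_v(-t^2)$ over balls $L$ centered at $0$. Let $L^*$ be the dual of $L$ for $\psi_v(2st)$. If $L\subset L^*$, the integrand is a character of $L$. So the integral is nonnegative, and it is positive for small $L$. If $L\supset L^*$, Weil's formula and $\mu_v(1)=1$ show that it is a positive multiple of the integral over $L^*$. So the trace is positive.
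\end{proof}

\section{The Group $Sp_4$}\label{sp4}
Embed $GL_2$ in $Sp_4$ by $g\mapsto\mathrm{diag}(g,{}^tg^{-1})$, and let $\mathbf N$ be the group of matrices $\mathbf n(X)=\left(\begin{smallmatrix}1&X\\&1\end{smallmatrix}\right)$ with $X$ symmetric. Let $L_0=SL_2\subset GL_2$. Let $L_1,L_2$ be the long root copies of $SL_2$ attached to $X_{11},X_{22}$. We write $n_j,\bar n_j,w_j,h_j$ for the elements of Section \ref{basic} in the cover of $L_j$.

In the four-fold cover, \eqref{rel} holds for $L_1$ and $L_2$, whose covers commute. It holds for $L_0$ with $[s,t]$ in place of $(s,t)$. Conjugation by $w_0$ interchanges $h_1(t)$ and $h_2(t)$, and $h_0(t)=h_1(t)h_2(t)^{-1}$. Let $U$ be the Heisenberg unipotent radical normalized by $L_2$. It contains $n_0$ and $n_1$.

Let $I(s_1,s_2)$ be induced from $\cT\otimes\cT$, with $h_1(t_1)h_2(t_2)$ acting by $|t_1|^{2+s_1}|t_2|^{1+s_2}r(t_1)\otimes r(t_2)$. The constant term of its Eisenstein series involves $\zeta^S(z)/\zeta^S(z+1)$ for $z=2s_1\pm2s_2$, $4s_1$, $4s_2$. Multiply the series by $(s_1-s_2-\frac12)(s_2-\frac14)$ and evaluate at $(\frac34,\frac14)$. We obtain an automorphic form $\Theta=\Theta_f$, which is nonzero for some $f$.

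Only the longest Weyl element contributes both poles to the constant term along the Borel subgroup, and this constant term determines $\Theta$. Likewise only one of the four terms of the constant term $\Theta_U$ has both poles. Thus on $L_2$ the function $\Theta_U$ is the theta function attached to a section $f'\in I(-\frac34,\frac14)$. The map $f\mapsto f'$ is a residue of the intertwining operator for $w_1$.

At $p\notin S$, $\Theta$ generates the local theta representation $\Pi_p$. We use two known facts.
\begin{itemize}
\item[(a)] $\Pi_p$ is irreducible, and its Jacquet module for the Borel subgroup is $|t_1|^{5/4}|t_2|^{3/4}\,V\otimes V$ \cite[\S2]{Gao}.
\item[(b)] For almost all $p$, $\Pi_p$ has no nonzero Whittaker functional, for any generic character \cite{Le}. See also \cite[Theorem 1.1]{K-O-W}.
\end{itemize}

For a symmetric matrix $T$ over $F$ put
\[
A_T(g)=\int_{\mathbf N(F)\backslash \mathbf N(\A)}\Theta(\mathbf n(X)g)\psi(-\mathrm{tr}\,TX)\,dX .
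\]
Then $A_{{}^t\gamma T\gamma}(g)=A_T(\gamma g)$ for $\gamma\in GL_2(F)$. We write $A_{m,m'}$ when $T=\mathrm{diag}(m,m')$.

Fix a nonzero $m\in\cO_S$. Extend $\omega_m$ to $U$ by
\[
\omega_m(n_0(u))\Phi(t)=\Phi(t+u),\quad
\omega_m(\mathbf n(X))\Phi(t)=\psi(-m(X_{11}+2tX_{12}+t^2X_{22}))\Phi(t).
\]
The Fourier--Jacobi coefficient is the function on the cover of $L_2(\A)$ given by
\[
\varphi(g)=\int_{U(F)\backslash U(\A)}\Theta(ug)\sum_{\xi\in F}\omega_m(ug)\Phi(\xi)\,du .
\]
For $K$-finite $\Phi$, the function $\bar\varphi$ is genuine, $K$-finite and of uniform moderate growth. Unfolding the sum over $\xi$ gives
\begin{equation}\label{FJ}
W_{m'}(\varphi)(g)=\int_\A A_{m,m'}(n_0(u)g)\,\omega_m(g)\Phi(u)\,du\qquad(m'\in F).
\end{equation}

We have $A_{m,0}(g)=A_{0,m}(w_0g)$. Expand $A_{0,m}$ along $n_0$. By (b) only the constant term survives, so $A_{0,m}=W_m(\Theta_U)$. Define $\bW(g)\in\cT$ by $\bW(g)(t)=|t|^{-5/4}A_{0,m}(h_1(t)g)$. For $g$ over $F_S$ we have
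\begin{equation}\label{bW}
\bW(g)=c_S(1\otimes\lambda_m)J_mf'(g),
\end{equation}
where $J_m$ is taken in $L_2$. By \eqref{FJ}, $\varphi_0(h(t)g)=|t|^{3/4}\mu(mt)\,\phi(g)(t)$, where
\begin{equation}\label{phi}
\phi(g)=\int_\A\bW(w_0n_0(u)g)\,\omega_m(g)\Phi(u)\,du,\qquad
\phi(h(t)g)=|t|^{3/4}\mu(mt)r(t)\phi(g).
\end{equation}
In particular $\bar\varphi_0\in I(-1/4)$.

\begin{lemma}\label{lem2}
The function $\bar\varphi$ is of theta type at almost every $p$.
\end{lemma}
\begin{proof}
At $p$, the map $(\Theta,\Phi)\mapsto\varphi$ factors through $\mathcal V=(\Pi_p\otimes\omega_m)_U$. On the maximal unipotent subgroup, $\omega_m$ is compactly induced from $\mathbf N$. So the Jacquet module of $\mathcal V$ is the twisted Jacquet module of $\Pi_p$ for $(\mathbf N,\mathrm{diag}(m,0))$. Conjugate by $w_0$. By (b), $n_0$ then acts trivially, so we obtain a quotient of $(\Pi_p)_U$.

By (a), $(\Pi_p)_U$ is irreducible, and $h_1(t^2)$ acts on it by $|t^2|^{5/4}$. As in \eqref{phi}, it follows that $h(t^2)$ acts on the Jacquet module of $\mathcal V$ by $|t^2|^{3/4}$. So this module is a multiple of $|t|^{3/4}\overline V$.

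Frobenius reciprocity maps $\mathcal V$ to a multiple of $\overline{I_p(-1/4)}$, with cuspidal kernel. A cuspidal submodule is a direct summand and has no spherical vector. Hence a spherical vector of $\mathcal V$ generates $0$ or a copy of $\overline{\Theta_p}$.
\end{proof}

So Proposition \ref{prop2} applies to $\bar\varphi$, with a sufficiently large set $S'\supset S$.

\begin{lemma}\label{lem3}
For some $f$, the function $A_{1,1}$ is not zero on the cover of $Sp_4(F_S)$.
\end{lemma}
\begin{proof}
Take $m=1$ and $\Phi_p=1_{\cO_p}$ for $p\notin S$. By irreducibility, the restrictions of the $\Theta_U$ to $L_2$ give all theta functions unramified outside $S$. Since $\lambda_1\neq0$, we get $\bW\ne0$ over $F_S$. So $\varphi_0\ne0$ for some data. By irreducibility again, every such theta function has the same constant term as some $\bar\varphi$. Since $\lambda_{-1}=\lambda_1\circ r(i)\ne0$, \eqref{key} shows that the two also have the same coefficient $W_{-1}$. So $W_1(\varphi)(1)\ne0$ for some data. Now use \eqref{FJ}.
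\end{proof}

We can now compute the Fourier coefficients of $\Theta$.

\begin{proposition}\label{prop4}
Let $T=\left(\begin{smallmatrix}m&d\\d&*\end{smallmatrix}\right)$ have entries in $\cO_S$ and determinant $D\in\cM$. Suppose that $m=t^2$ and $D=\delta^2$ with $t,\delta\in F_S^\times$. Suppose also that on $\cT^S$
\[
N(m)^{1/8}\lambda_m=\tau_1\,\lambda_1\circ r(t),\qquad N(mD)^{1/8}\lambda_{mD}=\tau_2\,\lambda_1\circ r(t)
\]
for some numbers $\tau_1,\tau_2$. Put $\nu=\prod_{p\mid D,\,p\nmid m}(1+\mu_p(mD))$ and $g_T=h_2(\delta)h_0(t)n_0(d/m)_S$. Then for all $g$ over $F_S$
\[
\tau_2\,A_T(g)=N(D)^{-3/4}\,\nu\,\mu_S(t)\,\tau_1\,A_{1,1}(g_Tg).
\]
\end{proposition}
\begin{proof}
Put $m'=D/m$, and take $\Phi_p=1_{d/m+\cO_p}$ for $p\notin S$. Since $A_T(g)=A_{m,m'}(n_0(d/m)g)$, \eqref{FJ} gives
\[
W_{m'}(\varphi)(1)=\int_{F_S}A_T(n_0(u-d/m))\Phi_S(u)\,du .
\]
Define a bilinear form on $\cT$ by $\beta(\Psi',\Psi)=\int_C\mu(ia)\Psi'(a)\Psi(a)\,da$. Translation of $a$ shows that $r(t)\otimes r(t)$ multiplies $\beta$ by $\mu(it)$. Since $r(t)^{-1}=[t,i]\,r(t)$, we get
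\begin{equation}\label{beta}
\beta(r(t)^{-1}\Psi',r(t)\Psi)=\mu_S(t)\beta(\Psi',\Psi).
\end{equation}
Let $\Psi\in\cT^S$. Apply \eqref{key} to $\bar\varphi$, with index $-m'$ and weight $r(im)\Psi$, and take complex conjugates. As $\lambda_{-m'}\circ r(im)=\lambda_{mD}$, we obtain
\[
\lambda_{mD}(\Psi)\,W_{m'}(\varphi)(1)=2\int_{F_{S'}}\beta(\phi(wn(b)),\Psi)\psi(-m'b)\,db .
\]

We carry out the integrations over $u$ and $b$ at each $p\in S'\setminus S$. We may discard any term on which $r(\cO_p^\times)$ acts by the quadratic character, since $\beta(\cdot,\Psi)$ kills it. The function $\bW(w_0n_0(u))$ is constant for $u\in\cO_p$. For $u\notin\cO_p$ it equals $\bW(h_0(1/u))$. This vanishes unless $mu^2\in\cO_p$, depends only on $u(1+p)$, and is discarded when $u$ has odd valuation. There are three cases.

\emph{Case $p\nmid m$.} Here $\phi$ is spherical at $p$. As in \eqref{sph}, the integration multiplies by $1$ if $p\nmid D$, and by $1+\mu_p(m')$ if $p\mid D$.

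\emph{Case $p\mid m$, $p\nmid D$.} Here $d$ is a unit. For $b\in\cO_p$ we have
\[
\omega_m(wn(b))\Phi_p(u)\,\psi(-m'b)=\mu_p(m)|m|_p^{1/2}\psi(\pm2du)1_{\cO_p}(mu).
\]
The range $u\in\cO_p$ gives the factor $\mu_p(m)|m|_p^{1/2}$. The shell $|u|=q$ is discarded. The shells $|u|\ge q^2$ give zero, since $\psi(2du)$ is nontrivial on $p^{-1}$.

For $b\notin\cO_p$, \eqref{rel} reduces us to $\phi(\bar n(1/b))$. In the Fourier transform, $\bar n(1/b)$ acts by $\psi(mu^2/b)$, which is $p^{-1}$-periodic on $m^{-1}\cO_p$. So $\omega_m(\bar n(1/b))\Phi_p$ is supported in $m^{-1}(d+p)$. There $mu^2\notin\cO_p$, so this range gives zero.

\emph{Case $p\mid m$, $p\mid D$.} Here $p\mid d$, the valuation of $m$ is one, $m'$ is a unit, and $\Phi_p=1_{\cO_p}$. The range $b\in\cO_p$ again gives $\mu_p(m)|m|_p^{1/2}$. For $b\notin\cO_p$, the element $\bar n(1/b)$ fixes $\Phi_p$. By \eqref{phi} the shell $|b|=q$ is discarded, and the larger shells give zero.

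Since $\prod_{p\notin S}\mu_p(m)=\mu_S(m)=1$, we conclude from \eqref{bW} that
\begin{equation}\label{main}
\lambda_{mD}(\Psi)\int_{F_S}A_T(n_0(u-d/m))\Phi_S(u)\,du
=\frac{2c_S\,\nu}{N(m)^{1/2}}\,\beta\big((1\otimes\lambda_m)\cJ_{m,m'}(f,\Phi_S),\Psi\big),
\end{equation}
where
\[
\cJ_{m,m'}(f,\Phi_S)=\int_{F_S}\int_{F_S}J_mf'(w_0n_0(u)w_2n_2(b))\,\omega_m(wn(b))\Phi_S(u)\,\psi(-m'b)\,du\,db .
\]
By the Casselman--Wallach theorem \cite{Wa}, both sides of \eqref{main} are continuous in $f$ and $\Phi_S$ for the smooth topologies. So we may drop the assumption of $K$-finiteness.

Put $t'=\delta/t$, $\mathbf h=h_2(\delta)h_0(t)$ and $\Phi'(u)=\Phi_S(t'u/t)$. Then $\mathbf h=\pm h_1(t)h_2(t')$. Since $\delta$ is a square, $r(t)^{-1}=\pm r(t')$ with the same sign. We claim that
\begin{equation}\label{scale}
\cJ_{1,1}(\mathbf hf,\Phi')=|t|^{7/4}|t'|^{3/4}\,(r(t)^{-1}\otimes r(t))\,\cJ_{m,m'}(f,\Phi_S).
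\end{equation}
Indeed, $h_1(t)$ commutes with $L_2$, and $w_0n_0(u)h_1(t)=h_2(t)w_0n_0(u/t)$. By \eqref{Jscale} and the substitution $u\mapsto tu$, it contributes $|t|^{7/4}(1\otimes r(t))$ and turns $J_1,\omega_1$ into $J_m,\omega_m$. Next, applying $h_2(t')$ to $f$ and $\omega_1(h(t'))$ to the Schwartz function translates the inner integral by $h(t')$. By the transformation rule in \eqref{phi}, this contributes $|t'|^{5/4}\mu_S(t')(r(t')\otimes1)$ and turns $\psi(-b)$ into $\psi(-m'b)$. Removing the factor $\mu_S(t')|t'|^{1/2}$ in $\omega_1(h(t'))$ gives \eqref{scale}.

Now write \eqref{main} for the identity matrix, with data $\mathbf hf$, $\Phi'$ and $r(t)\Psi$. By \eqref{beta} and \eqref{scale}, it reads
\[
\lambda_1(r(t)\Psi)\int_{F_S} A_{1,1}(\mathbf hn_0(u))\Phi_S(u)\,du
=2c_S|t|^{3/4}|t'|^{7/4}\mu_S(t)\,\beta\big((1\otimes\lambda_1r(t))\cJ_{m,m'},\Psi\big).
\]
Choose $\Psi$ with $\lambda_1(r(t)\Psi)\ne0$, and compare with \eqref{main}. The absolute values combine to
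\[
N(mD)^{1/8}N(m)^{-5/8}|t|^{-3/4}|t'|^{-7/4}=N(D)^{-3/4}.
\]
Since $\Phi_S$ is arbitrary, we get the Proposition for $g=1$. The general case follows by translating $f$.
\end{proof}

\section{The Proof of Theorem \ref{th1} and its Corollaries}
In this section Hilbert symbols are taken over $F_S$. Quadratic reciprocity then reads $(u/v)_2=[u,v](v/u)_2$.

\subsection{The proof of the Theorem}
If $p\mid a$, then $bc$ is a square modulo $p$, so $\mu_p(abc)=\mu_p(a)$. The same holds for $b$ and $c$. By Proposition \ref{prop3}, the two sides of the Theorem vanish together. We assume that they are not zero.

Note that $z$ is prime to $abc$. Choose square roots of $a,b,c$ in $F_S$; they are themselves squares. Put $X=x\sqrt a$, $Y=y\sqrt b$, $Z=z\sqrt c$ and $\delta=\sqrt a\sqrt b$. Choose $\gamma=\left(\begin{smallmatrix}x&x'\\y&y'\end{smallmatrix}\right)\in SL_2(\cO_S)$. We apply Proposition \ref{prop4} to $T=\mathrm{diag}(a,b)$ and to $T'={}^t\gamma T\gamma$.

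For $T$ take $t=\sqrt a$. By Proposition \ref{prop1}, $\lambda_{a^2b}=N(a)^{-3/4}\,\overline{g(b,a)}\,\lambda_b$ on $\cT^S$. So
\[
\tau_1=\tau(a),\qquad \tau_2=(b/a)_4\,\overline{G(a)}\,\tau(b),\qquad \nu=|\tau(b)|^2 .
\]

The first entry of $T'$ is $cz^2$, and we take $t=Z$. For $l\in\cM$ prime to $z$, Proposition \ref{prop1} gives $\lambda_{lz^2}=\alpha_l\,\lambda_l\circ r(Z)$ on $\cT^S$, with $\alpha_l\ne0$. The ratio $\alpha_l/\alpha_1$ is the product of $(l/p)_4$ over the $p$ at which $z$ has odd valuation. Since $ab$ is a square modulo every $p\mid z$, we get $\alpha_{abc}/\alpha_c=(ab/z)_4=\pm1$. So for $T'$
\[
\tau_2/\tau_1=(ab/z)_4\,\tau(abc)/\tau(c),\qquad \nu=|\tau(a)\tau(b)|^2 .
\]

The rational lift of $\gamma$ is $\bar n_0(y/x)h_0(x)n_0(x'/x)$. At $p\nmid x$ this lies in the split maximal compact subgroup. At $p\mid x$ it equals, by \eqref{rel},
\[
[x,y]_p\;n_0(x/y)h_0(y)^{-1}w_0n_0(y'/y).
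\]
Hence $A_{T'}(g)=(y/x)_2\,A_T(\gamma_Sg)$ for $g$ over $F_S$. The element $g_T\gamma_Sg_{T'}^{-1}$ lies over the rotation with first column $(X/Z,Y/Z)$. Multiplying out, we find that it equals $[X,Z]\,\rho$, where
\[
\rho=\bar n_0(Y/X)h_0(X/Z)n_0(-Y/X).
\]
Combine the two formulas from Proposition \ref{prop4}, and use $[X,Z]\mu_S(Z)=\mu_S(X/Z)\mu_S(x)$. We obtain
\begin{equation}\label{rot}
A_{1,1}(\rho g)=\mu_S(X/Z)\,\mu_S(x)\sym yx_2\sym{ab}z_4\,Q\,A_{1,1}(g),
\end{equation}
where
\[
Q=\sym ba_4\frac{\overline{G(a)\tau(a)}\,\tau(b)\tau(c)}{\tau(abc)} .
\]

The element $\rho$ depends only on the point $(X/Z,Y/Z)$ of the circle over $F_S$. So we can find its action from the case $a=b=c=1$, where $Q=1$. Take $(x,y,z)=(u^2-v^2,2uv,u^2+v^2)$ with $u,v$ coprime, and put $\sigma=v/u$. Then $(x/y)_2=1$, and $[x,uv]=[1-\sigma,\sigma][1+\sigma,-\sigma]=1$. Hence
\[
\mu_S(x)(y/x)_2=\mu_S(x)[x,2]=\mu_S(2x)=\mu_S(1+z/x).
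\]
Since $F$ is dense in $F_S$, these points are dense in the circle. By continuity,
\[
A_{1,1}(\rho g)=\mu_S(X/Z)\,\mu_S(1+Z/X)\,A_{1,1}(g)
\]
for all $X,Y,Z\in F_S^\times$ with $X^2+Y^2=Z^2$. Comparing with \eqref{rot} and using Lemma \ref{lem3}, we get
\begin{equation}\label{Q}
Q=\sym{ab}z_4\sym yx_2\mu_S(x)\,\mu_S(1+Z/X).
\end{equation}
The right side is $\pm1$.

It remains to show that $\overline{G(a)\tau(a)}=\tau(a)$. Replacing $a$ by $16a$ changes neither side, so we may assume $a\ne\pm1$. Apply \eqref{Q} with $b=c=1$ and $(x,y,z)=(2,1-a,1+a)$. Then $1+Z/X=(1+\sqrt a)^2/(2\sqrt a)$, so the last three factors are $1$. The first is
\[
(-1/z)_4=[i,1+a]=[i\sqrt a,1-i\sqrt a]\,[-i\sqrt a,1+i\sqrt a]=1 .
\]
This proves the identity, and with it the Theorem. Together with Proposition \ref{prop3}, the identity also gives \eqref{patt}. \qed

\subsection{The proof of Corollary \ref{cor1}}
By the product formula $\mu_{\pi_j}(\pi_j)=1$, so $\mu_{\pi_j}(m)=\big(\frac{m/\pi_j}{\pi_j}\big)_2$. Proposition \ref{prop3} gives the first claim.

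Join $\pi_j$ and $\pi_l$ by an edge when $(\pi_j/\pi_l)_2=-1$; this is symmetric by reciprocity. A product of some of the $\pi_j$ has nonzero coefficient exactly when its induced subgraph has all degrees even. Suppose this holds for $m$, and that $k\ge2$.

Gallai's theorem \cite[Problem 5.17]{Lo} says that the vertices of any graph can be split into two sets, possibly empty, each inducing a subgraph with all degrees even. Apply it to $\pi_2,\dots,\pi_k$. We get $m=abc$ with $a=\pi_1$ and $\tau(b)\tau(c)\ne0$. Counting edges shows that the product of any two of $a,b,c$ is a square modulo the third. So the conic $ax^2+by^2=cz^2$ has points everywhere locally, and at $p\mid c$ it has a primitive point with $z=1$. By the Hasse principle and weak approximation it has a point as in Theorem \ref{th1}. Now apply the Theorem and use induction on $k$. \qed

\subsection{The proof of Corollary \ref{cor2}}
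Put $s(l)=\tau(al)/(\tau(a)\tau(l))$ for $l=b,c,bc$. Suppose that $x^2+ay^2=lz^2$ is a solution as in Theorem \ref{th1}, with $y/x$ small at the finite places of $S$. Then
\[
s(l)=(a/z)_4\,\mu_S(x)\,[x,y]\,(x/y)_2=\pm1 .
\]
We must show that $s(b)s(c)s(bc)=\mathrm R(a,b,c)$. The computation follows that of Friedlander and Iwaniec \cite{F-I} for the Jacobi--Kubota symbol. We drop the subscript $2$.

Let $(x_1,y_1,z_1)$ be the given solution for $l=b$. By weak approximation, choose a solution $(x_2,y_2,z_2)$ for $l=c$ with $y_2z_2$ prime to $y_1z_1bc$, and with $y_2/x_2$ much smaller than $y_1/x_1$ at the finite places of $S$. Then
\[
x_3=x_1x_2-ay_1y_2,\qquad y_3=x_1y_2+x_2y_1,\qquad z_3=z_1z_2
\]
is a solution of the same kind for $l=bc$. Modulo $F_S^{\times2}$ we have $x_3\equiv x_1x_2$ and $y_3\equiv x_2y_1$. Hence the three quartic symbols have product $1$, and $\prod_j\mu_S(x_j)[x_j,y_j]=[x_2,y_1y_2]$.

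From $x_3y_2\equiv-y_1cz_2^2\pmod{y_3}$ we get $(x_3/y_3)=(y_1y_2c/y_3)$. Also $(y_3/y_1)=(x_1y_2/y_1)$ and $(y_3/y_2)=(x_2y_1/y_2)$. By reciprocity,
\[
\prod_j(x_j/y_j)=[y_1y_2,y_3][y_1,y_2](y_3/c)=[x_2,y_1y_2](y_3/c).
\]
Thus $s(b)s(c)s(bc)=(y_3/c)$. Modulo $c$, the element $x_2/y_2$ is a square root of $-a$, and $y_3\equiv y_2(x_1+y_1\sqrt{-a})$. Finally $(y_2/c)=(c/y_2)=1$, because $cz_2^2\equiv x_2^2\pmod{y_2}$. The choice of $\sqrt{-a}$ is immaterial, since $b$ is a square modulo $c$. \qed

\end{document}
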